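\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\nb}{\overline\nabla}
\newcommand{\s}{\mathsf s}

\title[Large deviations for the Boltzmann--Fermi--Dirac equation]{Large deviations for the inhomogeneous Boltzmann--Fermi--Dirac equation}
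\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a stochastic gas of fermions with free transport and local collisions, in dimension $d\ge2$, and we prove a large deviation principle for its density and collision flux, on arbitrary time intervals and with matching bounds on all paths. The rate function is the Poissonian action of the Boltzmann--Fermi--Dirac equation. The result requires the positivity of a quartic form associated with the collision kernel, and we show that this condition is also necessary.
\end{abstract}

\maketitle

\section{Introduction}

The probability that a gas follows a path other than the solution of its kinetic equation is expected to be exponentially small. The expected rate is the relative entropy between the observed collision flux and the Poisson flux prescribed by the Stosszahlansatz. For the Boltzmann equation this action was derived formally by Bouchet \cite{Bo}, after the rigorous analysis by Rezakhanlou \cite{Re} of a model with one space dimension and finitely many velocities.

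In higher dimension only partial results are available. For hard spheres, Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} obtain large deviation estimates for short times, with a lower bound restricted to solutions of a biased Boltzmann equation. For a stochastic model on a phase space mesh, Wu \cite{Wu} proves a large deviation principle at fixed mesh, and identifies the limit of the rate functions, with a velocity cutoff, along biased regular paths. Restricted lower bounds appear also in the space homogeneous case \cite{BBBC,BBBO,He}, where the upper bound goes back to L\'eonard \cite{Le}, and where Heydecker \cite{He} showed that the expected rate is wrong on some paths that do not conserve the energy. To our knowledge, matching bounds on all paths have not been established for any space inhomogeneous Boltzmann equation with local collisions in dimension $d\ge2$.

Here we solve this problem for fermions. The microscopic dynamics is an exclusion process on phase space cells carried by the free flow. It is a space dependent relative of the Kac model for fermions of Colangeli, Pezzotti and Pulvirenti \cite{CPP}, and as in that paper the kernel vanishes for large relative velocities. The time interval is arbitrary, the velocities are unbounded, the initial state may be far from equilibrium, and no regularity is asked of the deviating path.

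The answer depends on the kernel. The collision rate $ff_*(1-f')(1-f'_*)$ contains the term $ff_*f'f'_*$, which cancels in the kinetic equation but not in the action. This term is not weakly continuous, because oscillations in the direction of a collision invariant resonate in it. We prove that the expected action is the rate function for all times if and only if
\[
\int B\,g\,g_*\,g'\,g'_*\,\de v\de v_*\de\omega\ge0\qquad\text{for every real }g .
\]
The condition holds for isotropic scattering, in particular for three-dimensional hard spheres with a cutoff on the relative velocity. If it fails, some deviations are exponentially more likely than predicted.

The resonance prevents us from replacing the microscopic collision rate by a function of the macroscopic density, which is the usual route to the upper bound. We use instead the entropy balance for measure-flux pairs. It rewrites the action in terms of the entropies at the two endpoints and of the geometric mean of the forward and backward rates, and in this form each term is semicontinuous. For the classical homogeneous equation the balance is proved in \cite{BBBH}. Its use in the passage from particles to the kinetic equation is found in \cite{BBO}, see also \cite{Er}, and the symmetric form of the action for reversible chains in \cite{MPR}. The weak continuity of the cubic terms is essentially due to Lions \cite{Li}; we include a short proof.

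For the lower bound we show that every path of finite action is a limit of paths with bounded bias, with no loss in the action. We start with a convex combination and a convolution, as is customary \cite{BBBC,PR}. The difficulty is to remove the collisions at large velocities, since the flux may have infinite second moment and a direct truncation would have an unbounded cost in energy. We show that the truncation error is, up to a negligible term, the divergence of a small collision flux.

We do not treat classical particles, for which there is no bound on the density, and we do not identify the rate function when the positivity condition fails.

In Section 2 we define the action and prove the entropy balance, the semicontinuity properties and the approximation theorem. In Section 3 we introduce the particle system and prove the large deviation principle.

\section{The action functional}

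Fix $d\ge2$ and $T>0$. Set $\Omega=\bb T^d\times\bb R^d$ and $\jv=(1+|v|^2)^{1/2}$. When no measure is indicated, functions of $(x,v)$ or $(t,x,v)$ are integrated with respect to the Lebesgue measure. The free flow is $S_t(x,v)=(x+tv,v)$, and we write $f^\sharp_t=f_t\circ S_t$. For $\sigma\in L^1([0,T]\times\Omega)$, the equation $Df=\sigma$, where $D=\partial_t+v\cdot\nabla_x$, means that $f^\sharp_t=f_0+\int_0^t\sigma^\sharp_s\de s$ for all $t$.

\subsection*{The Boltzmann--Fermi--Dirac equation}
A collision is a point $(t,x,v,w,\omega)$ of $\mc K=[0,T]\times\Omega\times\bb R^d\times S^{d-1}$. With $y=(w\cdot\omega)\omega$ and $z=w-y$, its four velocities are the vertices of a rectangle,
\[
v,\qquad v_*=v+y+z,\qquad v'=v+y,\qquad v'_*=v+z .
\]
For a function $\phi(t,x,v)$ we denote by $\phi,\phi_*,\phi',\phi'_*$ its values at these velocities, and we set $\nb\phi=\phi'+\phi'_*-\phi-\phi_*$.

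\begin{assumption}\label{ass}
The kernel $B(w,\omega)\ge0$ depends only on $|w|$ and $|w\cdot\omega|$, it vanishes for $|w|>M$, and $0<\int B\de w\de\omega<\infty$.
\end{assumption}

Let $\mu=\frac12B\de w\de\omega$, with total mass $|\mu|$, and let $\lambda=\de t\de x\de v\,\mu(\de w,\de\omega)$. The measure $\lambda$ is invariant under the exchange of the two particles, and under the involution $\Upsilon$ that swaps $(v,v_*)$ with $(v',v'_*)$. These maps generate a group which is transitive on the four velocities. For $q\in L^1(\lambda)$ we define $\Div q\in L^1([0,T]\times\Omega)$ by $\int\phi\Div q=\int q\,\nb\phi\de\lambda$. Then $\Div(q\circ\Upsilon)=-\Div q$.

For $0\le f\le1$ set
\[
\Pi(f)=ff_*(1-f')(1-f'_*),\qquad \mc R(f)=\sqrt{\Pi(f)\,\big(\Pi(f)\circ\Upsilon\big)} .
\]
The Boltzmann--Fermi--Dirac equation is $Df=\Div\Pi(f)$, that is,
\begin{equation}\label{BFD}
Df=\int B\,\big[f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big]\de w\de\omega .
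\end{equation}
For integrable kernels it is globally well posed \cite{Do}. We shall often use
\begin{equation}\label{lip}
\Pi(f)\le f,\qquad \mc R(f)\le\frac{f+f_*}2,\qquad \int|\Pi(f)-\Pi(g)|\de\lambda\le4|\mu|\int|f-g| .
\end{equation}

\subsection*{Measure-flux pairs}
Let $\ms F=\{f\in L^1(\Omega):0\le f\le1\}$, and let $\ms M$ be the set of finite positive measures on $\mc K$. Both carry the topology of weak convergence of measures, tested against bounded continuous functions. We work in the metrizable space $\ms X=D([0,T];\ms F)\times\ms M$, with the Skorokhod topology on the first factor.

\begin{definition}
We denote by $\ms S$ the set of $(f,Q)\in\ms X$ such that $f$ is continuous and, for all $t\in[0,T]$ and $\phi\in C_b(\Omega)$,
\begin{equation}\label{bal}
\int f^\sharp_t\phi-\int f_0\phi=Q\big(1_{[0,t]}\nb\tilde\phi\big),\qquad \tilde\phi(s,x,v)=\phi(x-sv,v).
\end{equation}
\end{definition}

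If $Q=q\lambda$ we identify $Q$ with $q$, and \eqref{bal} reads $Df=\Div q$. For $0\le r\in L^1(\lambda)$ set
\[
\E(Q|r)=\sup_{F\in C_b(\mc K)}\Big\{Q(F)-\int(e^F-1)\,r\de\lambda\Big\}.
\]
This equals $\int(q\log\frac qr-q+r)\de\lambda$ if $Q=q\lambda$, and $+\infty$ if $Q$ is not absolutely continuous.

Let $\s(a)=a\log a+(1-a)\log(1-a)$ and $\mc H(f)=\int\s(f)$. Since $\s$ is the Legendre transform of $b\mapsto\log(1+e^b)$,
\begin{equation}\label{sbound}
0\le-\s(f)\le f\jv+e^{-\jv},
\end{equation}
and, for every locally bounded $U$ with $e^{-U}\in L^1(\Omega)$,
\begin{equation}\label{dual}
\int\big[\s(f)+Uf\big]=\sup_{\psi\in C_c(\Omega)}\Big\{\int\psi f-\int\log\big(1+e^{\psi-U}\big)\Big\}.
\end{equation}
Taking $U=\jv^{1/2}$, we see that $\mc H$ is lower semicontinuous on the subsets of $\ms F$ where $\int f\jv$ is bounded.

Fix an initial profile $\rho=(1+e^u)^{-1}$, where $u$ is measurable and
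\begin{equation}\label{u}
C^{-1}|v|^2-C\le u(x,v)\le C(1+|v|^2).
\end{equation}
This includes local Fermi--Dirac distributions with bounded parameters and temperature bounded away from zero. The corresponding relative entropy is
\[
\Ent(f|\rho)=\int\big[\s(f)+uf+\log(1+e^{-u})\big].
\]
By \eqref{sbound} it is finite if and only if $\int f\jv^2<\infty$.

\begin{definition}[Action]
For $(f,Q)\in\ms S$ we set
\[
I(f,Q)=\Ent(f_0|\rho)+\E\big(Q\,|\,\Pi(f)\big),
\]
and we set $I=+\infty$ on $\ms X\setminus\ms S$.
\end{definition}

Thus $I$ vanishes only at the solution of \eqref{BFD} with datum $\rho$, paired with its flux $\Pi(f)$. If $I(f,Q)<\infty$, then \eqref{bal} with $\phi=\min(\jv,n)$ gives $\sup_t\int f_t\jv<\infty$, because $|\nb\phi|\le2M$.

\subsection{Entropy balance}

\begin{lemma}\label{l:int}
Let $0\le r\le1$ satisfy $\int r\jv\de\lambda<\infty$, and let $Q\in\ms M$ satisfy $\E(Q|r)<\infty$. Then $Q=q\lambda$, and $q\log\jv$, $q\log q$ and $q\log r$ belong to $L^1(\lambda)$.
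\end{lemma}

\begin{proof}
Young's inequality $qb\le q\log\frac qr-q+re^b$ with $b=\log\jv$ gives the first claim. The same inequality with $r=1$ gives $-q\log q\le(d+1)q\log\jv+\jv^{-d-1}$. The integrable function $q\log\frac qr$ is therefore the sum of $q\log q$, whose negative part is integrable, and of $-q\log r\ge0$. Hence both are integrable.
\end{proof}

\begin{proposition}\label{p:bal}
Let $(f,Q)\in\ms S$ satisfy $\sup_t\int f_t\jv<\infty$ and $\E(Q|\mc R(f))<\infty$. Then
\begin{equation}\label{sym}
\E(Q|\Pi(f))=\frac{\mc H(f_T)-\mc H(f_0)}2+\E(Q|\mc R(f))+\int\big(\Pi(f)-\mc R(f)\big)\de\lambda .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{lip} and Lemma \ref{l:int}, $q\log\mc R(f)$ is integrable. The function $\mc R(f)^2$ is the product of the eight factors $f,1-f,\dots,f'_*,1-f'_*$, all at most one. Hence the logarithm of each factor is integrable against $q\lambda$.

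Let $\s_n(0)=0$ and let $\dot\s_n(a)$ be $\log\frac a{1-a}$ truncated at $\pm n$. The chain rule along the characteristics gives
\[
\int\s_n(f_T)-\int\s_n(f_0)=\int q\,\nb\dot\s_n(f)\de\lambda .
\]
Since $|\s_n(a)|\le|\s(a)|+3a$, dominated convergence applies on both sides and yields
\[
\mc H(f_T)-\mc H(f_0)=2\int q\log\frac{\mc R(f)}{\Pi(f)}\de\lambda .
\]
This is \eqref{sym}.
\end{proof}

\subsection{Oscillations}
For a real function $g\in L^1\cap L^\infty(\bb R^d)$ set
\[
\mc N(g)=\int g\,g_*\,g'\,g'_*\de v\de\mu .
\]

\begin{definition}
The kernel $B$ is of \emph{positive type} if $\mc N(g)\ge0$ for all such $g$.
\end{definition}

\begin{remark}\label{r:ex}
Write the incoming velocities as $V\pm r\sigma_0/2$ and the outgoing ones as $V\pm r\sigma/2$, and let $b(r,\sigma_0\cdot\sigma)$ be the kernel in these variables. With $\Gamma(\sigma)=g(V+r\sigma/2)\,g(V-r\sigma/2)$,
\[
\mc N(g)=\frac12\int\de V\int_0^M r^{d-1}\de r\iint b(r,\sigma_0\cdot\sigma)\,\Gamma(\sigma_0)\Gamma(\sigma)\de\sigma_0\de\sigma .
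\]
Hence $B$ is of positive type whenever $b(r,\cdot)$ is a positive definite kernel on the sphere, and in particular when $b$ depends only on $r$. For $d=3$ this covers $B=|w\cdot\omega|\,1_{\{|w|\le M\}}$.

For an example of the opposite kind, let $B$ be the indicator of the set where $|y|$ and $|z|$ both lie in $[0.9,1.1]$. Let $g$ be supported on the four balls of radius $0.1$ centered at the vertices of a unit square, with value $-1$ on one ball and $1$ on the others. A collision contributes to $\mc N(g)$ only if it has one velocity in each ball, so $\mc N(g)<0$.
\end{remark}

We say that $f^n\in D([0,T];\ms F)$ \emph{converges tamely} to $f$ if
\begin{itemize}
\item $f^n\to f$ weakly-$*$ in $L^\infty([0,T]\times\Omega)$;
\item $\sup_{n,t}\int f^n_t\jv<\infty$;
\item the paths $t\mapsto(f^n_t)^\sharp$ have uniformly bounded variation in $L^1(\Omega)$.
\end{itemize}

We use the averaging lemma of \cite{GLPS} in the following form. If $F^n$ and $DF^n$ are bounded in $L^\infty((0,T)\times\Omega)$ and $\psi\in C_c^\infty(\bb R^d)$, then $\int F^n\psi\de v$ is relatively compact in $L^2((0,T)\times\bb T^d)$.

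\begin{lemma}\label{l:cubic}
Let $f^n$ converge tamely to $f$, and set $g^n=f^n-f$. Let $\mc G^n$ be the product of the values of $g^n$ at a fixed choice of one, two or three of the four velocities. Then $\int\phi\,\mc G^n\de\lambda\to0$ for every bounded measurable $\phi$ on $\mc K$.
\end{lemma}

\begin{proof}
Extend $(f^n)^\sharp$ as a constant to $t<0$, and define $F^n$ by $(F^n_t)^\sharp=\tau^{-1}\int_0^\tau(f^n_{t-s})^\sharp\de s$. Then $\int|F^n-f^n|\le C\tau$ and $|DF^n|\le1/\tau$. Since $\tau$ is arbitrary, the averaging lemma gives
\begin{equation}\label{aver}
\int g^n\psi\de v\to0\quad\text{in }L^2((0,T)\times\bb T^d),\qquad\psi\in C_c^\infty(\bb R^d).
\end{equation}

By the symmetries of $\lambda$ we may assume that $v_*$ is not among the chosen velocities. By the moment bound we may assume that $\phi$ vanishes for large $|v|$. Write $y=r\omega$, so that $\de w=\de r\de z$ with $z\in\omega^\perp$. Since $|\mc G^n|\le1$, by density in $L^1$ we may replace $\phi B$ by a product $\phi_0(t,x,v,\omega)\phi_1(r)\phi_2(z)$ of continuous functions with compact support.

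If $\mc G^n=g^n(v)$, the claim is the weak convergence of $g^n$. Otherwise $\mc G^n$ contains $g^n(v')$ or $g^n(v'_*)$. Let $\tilde g^n=\chi g^n$, where $\chi\in C_c^\infty(\bb R^d)$ equals one on a large ball. The integral is then bounded by a constant times the norm in $L^2(\de t\de x\de v\de\omega)$ of
\[
\int_{\bb R}\phi_1(r)\,\tilde g^n(v+r\omega)\de r\qquad\text{or}\qquad\int_{\omega^\perp}\phi_2(z)\,\tilde g^n(v+z)\de z .
\]
By Plancherel's theorem in $v$, the squared norm is a constant times $\int|\widehat{\tilde g^n}(t,x,\xi)|^2k(\xi)\de t\de x\de\xi$, where
\[
k(\xi)=\int\Big|\int_{\bb R}\phi_1(r)e^{ir\xi\cdot\omega}\de r\Big|^2\de\omega\qquad\text{or}\qquad k(\xi)=\int\Big|\int_{\omega^\perp}\phi_2(z)e^{i\xi\cdot z}\de z\Big|^2\de\omega .
\]
If $|\xi|\to\infty$ and $\xi/|\xi|$ converges, then for almost every $\omega$ the components of $\xi$ along $\omega$ and along $\omega^\perp$ both diverge. By the Riemann--Lebesgue lemma, the bounded function $k$ therefore vanishes at infinity. Large frequencies thus give a uniformly small contribution, and bounded frequencies give a vanishing one by \eqref{aver}.
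\end{proof}

\begin{proposition}\label{p:semi}
Let $f^n$ converge tamely to $f$. For every bounded $\phi\ge0$,
\begin{equation}\label{usc}
\limsup_n\int\phi\,\mc R(f^n)\de\lambda\le\int\phi\,\mc R(f)\de\lambda .
\end{equation}
Moreover,
\begin{equation}\label{quart}
\int\Pi(f^n)\de\lambda=\int\Pi(f)\de\lambda+\int\mc N\big((f^n-f)(t,x,\cdot)\big)\de t\de x+o(1).
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{quart}, expand $\Pi(f+g^n)$ in powers of $g^n$ and apply Lemma \ref{l:cubic}.

For \eqref{usc}, set $\gamma=\sqrt{f(1-f)}$, so that $\mc R(f)=\gamma\gamma_*\gamma'\gamma'_*$. By concavity, $f^n(1-f^n)\le l:=\gamma^2+(1-2f)g^n$. For any function $\theta$ on $\mc K$, bounded and bounded away from zero,
\[
\mc R(f^n)\le\tfrac12\big(\theta\,l\,l_*+\theta^{-1}l'\,l'_*\big).
\]
By Lemma \ref{l:cubic}, the left-hand side of \eqref{usc} is at most
\[
\frac12\int\phi\,\big[\theta(\gamma\gamma_*)^2+\theta^{-1}(\gamma'\gamma'_*)^2\big]\de\lambda .
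\]
With $\theta=(\gamma'\gamma'_*+\delta)/(\gamma\gamma_*+\delta)$, the bracket is at most $2\mc R(f)+\delta(\gamma\gamma_*+\gamma'\gamma'_*)$. Since $\gamma\gamma_*\le(f+f_*)/2$ is integrable, we conclude by letting $\delta\to0$.
\end{proof}

\begin{proposition}\label{p:fail}
If $B$ is not of positive type and $T$ is large enough, there are pairs $X_k\to X$ in $\ms X$ with $\limsup_kI(X_k)<I(X)<\infty$.
\end{proposition}

\begin{proof}
Choose $g$ with $\mc N(g)<0$. By truncation and scaling we may assume $|g|\le1_{\{|v|\le L\}}$. Set
\[
f=\tfrac12\,1_{\{|v|\le L\}},\qquad f^k=f+\tfrac12\,g(v)\cos(kv_1),
\]
where $v_1$ is the first coordinate of $v$. These functions do not depend on $(t,x)$, so $X=(f,0)$ and $X_k=(f^k,0)$ belong to $\ms S$. Moreover $f^k\to f$ tamely and $X_k\to X$.

In $\mc N(f^k-f)$, expand the product of the four cosines into sixteen exponentials. The two with phase $\pm k(v+v_*-v'-v'_*)_1$ are identically one. For almost every $\omega$, the other phases are $k$ times a nonzero linear function of $(v,r,z)$, so their contribution vanishes as $k\to\infty$. Hence $\mc N(f^k-f)\to\mc N(g)/128$.

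The entropies $\Ent(f^k|\rho)$ are bounded by a constant $C$ independent of $k$ and $T$, and $\E(0|\Pi(f^k))=\int\Pi(f^k)\de\lambda$. By \eqref{quart},
\[
\limsup_kI(X_k)\le I(X)+C+T\,\mc N(g)/128 . \qedhere
\]
\end{proof}

\subsection{Approximation of pairs with finite action}

\begin{definition}
A pair $(f,Q)\in\ms S$ is \emph{regular} if $\Ent(f_0|\rho)<\infty$ and $Q=G\,\Pi(f)\lambda$, where $G\ge0$ is bounded and vanishes for large $|v|$.
\end{definition}

\begin{theorem}\label{t:approx}
If $I(X)<\infty$, there are regular pairs $X_n\to X$ such that $\limsup_nI(X_n)\le I(X)$.
\end{theorem}

This holds whether or not $B$ is of positive type. We call $X$ \emph{attainable} if the conclusion holds for it. By a diagonal argument, $X$ is attainable as soon as it is the limit of attainable pairs $X_n$ with $\limsup_nI(X_n)\le I(X)$.

Set $\vartheta=\jv^{-d-3}$ and $\Phi(a)=a\log^+a$. The function $\Phi$ is convex and nondecreasing. We write
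\[
\|q\|_{\log}=\int|q|\log(2+|v|)\de\lambda,
\]
and we denote by $\|\cdot\|_{(2)}$ the $L^1$ norm with weight $\jv^2$, on $\Omega$, on $[0,T]\times\Omega$ or on $(\mc K,\lambda)$. By Lemma \ref{l:int}, $\|q\|_{\log}$ and $\int\Phi(q)\de\lambda$ are finite when $I(f,q)<\infty$. A path $f$ is called \emph{$\kappa$-interior} if $\kappa\vartheta\le f\le1-\kappa$. We shall use the convergence
\begin{equation}\label{C}
\|f^n_0-f_0\|_{(2)}\to0,\qquad\|q^n-q\|_{\log}\to0,\qquad\limsup_n\int\Phi(q^n)\de\lambda\le\int\Phi(q)\de\lambda .
\end{equation}

\begin{lemma}\label{l:cont}
Let $(f^n,q^n),(f,q)\in\ms S$ be $\kappa$-interior, with the same $\kappa>0$. If $I(f,q)<\infty$ and \eqref{C} holds, then $(f^n,q^n)\to(f,q)$ and $\limsup_nI(f^n,q^n)\le I(f,q)$.
\end{lemma}

\begin{proof}
By the balance equation, $f^n_t\to f_t$ in $L^1$ uniformly in $t$. By \eqref{sbound} and \eqref{u}, $\Ent(f_0^n|\rho)\to\Ent(f_0|\rho)$. By \eqref{lip}, $\Pi(f^n)\to\Pi(f)$ in $L^1(\lambda)$. Since $|\log\Pi(f^n)|\le C\log(2+|v|)$, dominated convergence gives $\int q^n\log\Pi(f^n)\de\lambda\to\int q\log\Pi(f)\de\lambda$. Finally, the positive part of $q^n\log q^n$ is controlled by \eqref{C} and the negative part by Fatou's lemma.
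\end{proof}

Let $j$ be a smooth probability density supported in the unit ball of $\bb R^{2d}$, and let $j_\e=\e^{-2d}j(\cdot/\e)$ for $\e\le1$. For a function on $[0,T]\times\Omega$ or on $\mc K$, set
\[
F^\e(t,x,v,\dots)=\int F(t,x-a-tb,v-b,\dots)\,j_\e(a,b)\de a\de b .
\]
This is an average of Galilean transformations. It commutes with $D$, $\Div$ and $\nabla_v$, and $(f^\e_t)^\sharp=j_\e*f_t^\sharp$. It maps $\kappa$-interior paths to $c\kappa$-interior paths, with $c$ depending only on $d$. By Jensen's inequality it does not increase $\int\Phi(q)\de\lambda$.

The next lemma shows that an error of small energy in the balance equation can be absorbed by adding particles at time zero.

\begin{lemma}\label{l:abs}
Let $(f,q)$ be $\kappa$-interior with finite action. Assume that
\[
Df^n=\Div q^n+\sigma^n,\qquad\|\sigma^n\|_{(2)}\to0,
\]
where the paths $f^n$ are $\kappa$-interior, each $q^n\ge0$ is bounded and vanishes for large $|v|$, and \eqref{C} holds. Then $(f,q)$ is attainable.
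\end{lemma}

\begin{proof}
Choose $\e_n\to0$ so slowly that $\e_n^{-2d}\int|\sigma^n|\to0$, and let $\tau^n=(\sigma^n)^{\e_n}$. Define $b^n\ge0$ by
\[
(b^n_t)^\sharp=\int_t^T(\tau^n_s)_+^\sharp\de s+\int_0^t(\tau^n_s)_-^\sharp\de s .
\]
Then $Db^n=-\tau^n$, $\sup b^n\le C\e_n^{-2d}\int|\sigma^n|\to0$, and $\|b^n_0\|_{(2)}\to0$. The pairs $\big((f^n)^{\e_n}+b^n,(q^n)^{\e_n}\big)$ therefore belong to $\ms S$ and satisfy \eqref{C}. For large $n$ they are $\kappa'$-interior, with a fixed $\kappa'>0$. They are regular, because on interior paths $\Pi$ is bounded away from zero when $v$ is bounded. Lemma \ref{l:cont} concludes the proof.
\end{proof}

The error produced by a velocity truncation does not have small energy in general, but its main part is a divergence in $v$. We now write such a term as the divergence of a collision flux, plus a function varying on a large scale $R$. Fix a Schwartz function $\zeta$ on $\bb R^d$ whose Fourier transform is real, even, and equal to one near the origin. Set $\zeta_R=R^{-d}\zeta(\cdot/R)$. In the next lemma, $t$ and $x$ play no role.

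\begin{lemma}\label{l:dip}
For $R\ge1$ there are kernels $K_R(\cdot\,;w,\omega)\colon\bb R^d\to\bb R^d$ such that
\begin{equation}\label{K}
\sup_{|w|\le M,\ \omega}\int|K_R(v;w,\omega)|\,(1+|v|/R)^2\de v\le CR
\end{equation}
and, for every vector field $A\in C_c^\infty(\bb R^d;\bb R^d)$,
\[
\nabla\cdot A=\nabla\cdot(\zeta_R*A)+\Div J,\qquad J(\cdot,w,\omega)=K_R(\cdot\,;w,\omega)*(1-\Delta)^dA .
\]
\end{lemma}

\begin{proof}
In Fourier variables $\widehat{\Div J}(\xi)=\int a\,\hat J\de\mu$, where
\[
a(\xi;w,\omega)=-(e^{-i\xi\cdot y}-1)(e^{-i\xi\cdot z}-1).
\]
Set
\[
\ell(\xi)=\int|a|^2\de\mu=4\int(1-\cos\xi\cdot y)(1-\cos\xi\cdot z)\de\mu .
\]
Since $\mu$ is nonzero and absolutely continuous, $\ell(\xi)>0$ for $\xi\ne0$. For small $\xi$,
\[
\ell(\xi)\ge c\int(\xi\cdot y)^2(\xi\cdot z)^2\de\mu\ge c'|\xi|^4 .
\]
By the Riemann--Lebesgue argument in the proof of Lemma \ref{l:cubic}, $\ell(\xi)\to4|\mu|$ at infinity. Hence $\ell(\xi)\ge c\min(|\xi|^4,1)$. The stated identity holds with
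\[
\hat K_R=\frac{i\xi\;\bar a\,\big(1-\hat\zeta(R\xi)\big)}{\ell(\xi)\,(1+|\xi|^2)^d},
\]
and $K_R$ is real.

All the $\xi$-derivatives of $a$ and $\ell$ are bounded, uniformly in $|w|\le M$ and $\omega$. At the origin, $a$ vanishes to second order and $\ell$ to fourth order. Therefore, for each multi-index $\beta$ and uniformly in $R$,
\[
|\partial^\beta\hat K_R|\le C_\beta|\xi|^{-1-|\beta|}\quad(|\xi|\le2),\qquad|\partial^\beta\hat K_R|\le C_\beta|\xi|^{1-2d}\quad(|\xi|\ge1).
\]
Moreover $\hat K_R=0$ for $|\xi|\le c/R$. Take a smooth dyadic partition of unity. Since $2d-1>d$, the part of $K_R$ with frequencies $|\xi|\ge1$ is bounded by $C\jv^{-d-3}$. The part with frequencies of order $2^{-k}$ is bounded by $C2^k2^{-kd}(1+2^{-k}|v|)^{-d-3}$. Summing over $1\le2^k\le CR$ gives \eqref{K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Let $X=(f,q)$.

\emph{Step 1.} For $\delta\in(0,1)$ let $f^{(\delta)}=(1-\delta)f+\delta\vartheta/2$. Since $\vartheta$ does not depend on $(t,x)$, the pair $(f^{(\delta)},(1-\delta)q)$ belongs to $\ms S$. It is $\delta/2$-interior and converges to $X$ as $\delta\to0$. We have $\Pi(f^{(\delta)})\ge(1-\delta)^4\Pi(f)$, and $\Pi(f^{(\delta)})\to\Pi(f)$ in $L^1(\lambda)$. Together with the convexity of $\Ent(\cdot|\rho)$, this shows that the upper limit of the action is at most $I(X)$. We may thus assume that $f$ is $\kappa$-interior, with $0<\kappa\le1/2$.

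The pairs $(f^\e,q^\e)$ have finite action and satisfy \eqref{C} as $\e\to0$. By Lemma \ref{l:cont} it is enough to show that $(f^\e,q^\e)$ is attainable for fixed $\e$. From now on the constants may depend on $\e$.

\emph{Step 2.} Let $\chi$ be smooth, with $1_{\{|v|\le1\}}\le\chi\le1_{\{|v|\le2\}}$. For $R\ge4(M+1)$ set $\chi_R=\chi(\cdot/R)$. The path
\[
\tilde f_R=\chi_Rf+(1-\chi_R)\kappa\vartheta
\]
is $\kappa$-interior and solves $D\tilde f_R=\Div(\chi_R(v)q)+\sigma_R$, where
\[
\int\phi\,\sigma_R=\int q\,\big[\nb(\chi_R\phi)-\chi_R(v)\nb\phi\big]\de\lambda .
\]
For a smooth function $U$ of the velocity,
\[
\nb U=-\int_0^1\!\!\int_0^1(y\cdot\nabla)(z\cdot\nabla)U(v+sy+s'z)\de s\de s' .
\]
Apply this to $U=(\chi_R-\chi_R(v))\phi$. On the collision rectangle, $\chi_R-\chi_R(v)$ and $\nabla\chi_R$ are $O(1/R)$, while $\nabla^2\chi_R$ is $O(1/R^2)$. All three vanish unless $R/2\le|v|\le3R$. Set
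\[
q_R=q\,1_{\{R/2\le|v|\le3R\}},\qquad k_R=\int q_R\de\lambda .
\]
By Leibniz's rule,
\[
\sigma_R=A_0+\nabla_v\cdot A_1+\nabla_v^2:A_2,\qquad|A_0|\le\frac C{R^2}\,\bar q_R,\qquad|A_1|+|A_2|\le\frac CR\,\bar q_R,
\]
where
\[
\bar q_R(t,x,v)=\int_0^1\!\!\int_0^1\!\!\int q_R(t,x,v-sy-s'z,w,\omega)\de\mu\de s\de s' .
\]
Since $\|q\|_{\log}<\infty$, we have $k_R\log R\to0$ as $R\to\infty$.

\emph{Step 3.} After mollification, $\sigma_R^\e=A_0^\e+\nabla_v\cdot A$ with $A=A_1^\e+\nabla_v\cdot A_2^\e$. The field $A$ is smooth in $v$ and supported in $|v|\le4R$. Placing the derivatives on the mollifier, we see that $|A|+|(1-\Delta_v)^dA|$ is bounded by $C/R$ times an average of translates of $\bar q_R$ in $(x,v)$. Lemma \ref{l:dip}, applied for each $(t,x)$, gives
\[
\sigma_R^\e=\Div J_R+e_R,\qquad e_R=A_0^\e+\nabla_v\cdot(\zeta_R*A).
\]
The derivative of $\zeta_R$ produces a second factor $1/R$, and the weight $\jv^2$ costs $R^2$. Using also \eqref{K}, we obtain
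\begin{equation}\label{small}
\|e_R\|_{(2)}\le Ck_R,\qquad\|J_R\|_{\log}\le Ck_R\log R,\qquad\|J_R\|_{(2)}<\infty .
\end{equation}
Again by \eqref{K}, for each $(t,w,\omega)$ the function $|J_R|$ is bounded by $C$ times an average of translates of $\bar q_R$, with $C$ independent of $R$. Jensen's inequality and dominated convergence then give, for every $b>0$,
\begin{equation}\label{Phi}
\int\Phi(b|J_R|)\de\lambda\le\int\Phi(Cb\,q_R)\de\lambda\to0\qquad\text{as }R\to\infty .
\end{equation}

\emph{Step 4.} The negative part of $J_R$ is realized by the reversed collisions. Set
\[
\hat q_R=(\chi_Rq)^\e+(J_R)_++(J_R)_-\circ\Upsilon\ \ge0 .
\]
Then $D\tilde f_R^\e=\Div\hat q_R+e_R$. By \eqref{small}, $\|\hat q_R-q^\e\|_{\log}\to0$ and $\|\hat q_R\|_{(2)}<\infty$. For $\theta\in(0,1)$, convexity gives
\[
\int\Phi(\hat q_R)\de\lambda\le(1-\theta)\int\Phi\Big(\frac{q^\e}{1-\theta}\Big)\de\lambda+\theta\int\Phi\Big(\frac{2|J_R|}\theta\Big)\de\lambda .
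\]
Letting first $R\to\infty$, with \eqref{Phi}, and then $\theta\to0$, we get $\limsup_R\int\Phi(\hat q_R)\de\lambda\le\int\Phi(q^\e)\de\lambda$.

Finally let $q^R=\min(\hat q_R,L)1_{\{|v|\le L\}}$, with $L$ so large that $\|\hat q_R-q^R\|_{(2)}\le1/R$. Then
\[
D\tilde f_R^\e=\Div q^R+\sigma^R,\qquad\sigma^R=e_R+\Div(\hat q_R-q^R),\qquad\|\sigma^R\|_{(2)}\to0 .
\]
The pairs $(\tilde f_R^\e,q^R)$ are $c\kappa$-interior and converge to $(f^\e,q^\e)$ in the sense of \eqref{C}. By Lemma \ref{l:abs}, $(f^\e,q^\e)$ is attainable.
\end{proof}

\section{Large deviations of the microscopic dynamics}

\subsection{The Fermi gas}
Let $h$ be the inverse of an integer, and partition $\Omega$ into cubes $C_\alpha$ of side $h$. The cells move with the free flow, so that at time $t$ the cell $\alpha$ occupies $S_tC_\alpha$. Each cell contains $m$ one-particle states, and by the exclusion principle its occupation number $n_\alpha$ lies in $\{0,\dots,m\}$. Set $N=mh^{-2d}$. We consider any sequence of parameters along which
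\[
h\to0,\qquad m\to\infty,
\]
with no relation between the two speeds, and we label it by $N$. We denote by $P_N$ the operator that averages a function on each cube $C_\alpha$, and by $\phi_\alpha$ the average of $\phi$ on $C_\alpha$.

The \emph{empirical density} $f^N_t$ equals $n_\alpha(t)/m$ on $S_tC_\alpha$. Thus $N\int f^N_t$ is the number of particles. Let $a_N$ be the indicator of the collisions for which the points $(x,v)$, $(x,v_*)$, $(x,v')$, $(x,v'_*)$ lie in four different cells at time $t$. Collisions form a point process on $\mc K$ with predictable intensity
\[
N\,\Pi_N\de\lambda,\qquad\Pi_N=a_N\,\Pi(f^N_{t-}).
\]
At each collision one particle is removed from each of the cells of $(x,v)$ and $(x,v_*)$, and one is added to each of the cells of $(x,v')$ and $(x,v'_*)$.

The rate of a transition is therefore proportional to the numbers of particles in the two departure cells and of empty states in the two arrival cells. The number of particles is conserved exactly, while momentum and energy are conserved up to the resolution of the cells. The total rate is at most $|\mu|$ times the number of particles, so the process is well defined. If $a_N=0$ then $\min(|y|,|z|)\le\sqrt d\,h$. Hence there is $\delta_N\to0$ such that, for every path $f$,
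\begin{equation}\label{diag}
\int(1-a_N)\,\Pi(f)\de\lambda\le\delta_N\int f .
\end{equation}

At time zero the $n_\alpha$ are independent and binomial, with parameters $m$ and $(1+e^{u_\alpha})^{-1}$. We denote by $\bb P^N$ the law of the process and by $\bb E^N$ the expectation.

\subsection*{Empirical flux}
The \emph{empirical flux} $Q^N\in\ms M$ gives mass $1/N$ to each collision that takes place. We set $X^N=(f^N,Q^N)\in\ms X$. This pair satisfies \eqref{bal} with $\phi$ replaced by $P_N\phi$ on the right-hand side.

We recall the exponential martingale of a point process \cite[Chapter VIII]{Br}. If $G\ge0$ is predictable and $\int G\,\Pi_N\de\lambda<\infty$, then
\begin{equation}\label{mart}
\exp\Big\{NQ^N(\log G)-N\int(G-1)\Pi_N\de\lambda\Big\}
\end{equation}
has expectation at most one, given the initial configuration. If $G$ is bounded, \eqref{mart} is the density of the process with intensity $NG\,\Pi_N$.

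\subsection{The large deviation principle}

\begin{theorem}\label{main}
Let $B$ satisfy Assumption \ref{ass} and let $u$ satisfy \eqref{u}.
\begin{itemize}
\item[(i)] For every $T>0$ and every open set $\mc O\subset\ms X$,
\[
\liminf_N\frac1N\log\bb P^N(X^N\in\mc O)\ge-\inf_{\mc O}I .
\]
\item[(ii)] If $B$ is of positive type, then for every $T>0$ the functional $I$ has compact sublevel sets and, for every closed set $\mc C\subset\ms X$,
\[
\limsup_N\frac1N\log\bb P^N(X^N\in\mc C)\le-\inf_{\mc C}I .
\]
\item[(iii)] If $B$ is not of positive type, then for every sufficiently large $T$ there are $X$ with $I(X)<\infty$ and $\delta>0$ such that, for every neighborhood $\mc O$ of $X$,
\[
\liminf_N\frac1N\log\bb P^N(X^N\in\mc O)\ge-I(X)+\delta .
\]
\end{itemize}
In particular, $X^N$ satisfies the large deviation principle with rate function $I$ for all $T>0$ if and only if $B$ is of positive type.
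\end{theorem}

For the density alone we obtain the Hamiltonian form of the action considered in \cite{BGSS,Bo,Re}, with the Pauli factors inserted.

\begin{corollary}\label{cor}
If $B$ is of positive type, $f^N$ satisfies the large deviation principle in $D([0,T];\ms F)$ with speed $N$. The rate function is infinite on discontinuous paths, and on continuous paths it equals
\[
\Ent(f_0|\rho)+\sup_p\Big\{\int f_Tp_T-\int f_0p_0-\int f\,Dp-\int\Pi(f)\big(e^{\nb p}-1\big)\de\lambda\Big\},
\]
where $p$ ranges over $C^1_c([0,T]\times\Omega)$.
\end{corollary}

\begin{remark}
The pair in (iii) has no collisions. The gas avoids them at a reduced cost by starting from a density with fine oscillations in the velocity, which the weak topology does not detect. This mechanism differs from the one in \cite{He}, since no energy is carried by large velocities.
\end{remark}

The proof rests on three lemmas. The first provides compactness, the second a local upper bound, and the third the lower bound at regular pairs.

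For $L>0$ let $\Gamma^N_L$ be the set of realizations of $X^N$ such that
\[
\sup_t\int f^N_t\jv\le L,\qquad Q^N(1+\log\jv)\le L,\qquad Q^N(t\in\Delta)\le\frac L{\log k},
\]
where the last bound is required for all the intervals $\Delta=[(i-1)T/k,\,iT/k]$ with $1\le i\le k$ and $2\le k\le N$. Let $\ms A_L$ be the set of limits of sequences $X^{N_k}\in\Gamma_L^{N_k}$ with $N_k\to\infty$.

\begin{lemma}[Compactness]\label{l:comp}
We have
\[
\lim_{L\to\infty}\limsup_N\frac1N\log\bb P^N(X^N\notin\Gamma^N_L)=-\infty .
\]
Every sequence $X^{N_k}\in\Gamma_L^{N_k}$ with $N_k\to\infty$ has a subsequence converging to some $(f,Q)\in\ms S$, and along it the densities converge tamely. The set $\ms A_L$ is compact.
\end{lemma}

\begin{proof}
By independence and \eqref{u}, $\bb E^N\exp(N\int f_0^N\jv)\le e^{CN}$. By \eqref{mart}, for $\phi\ge0$ and $b\ge1$,
\[
\bb P^N\Big(Q^N(\phi)>b+\int(e^\phi-1)\Pi_N\de\lambda\Big)\le e^{-Nb}.
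\]
We use this with $\phi=1$, $\phi=\log\jv$ and $\phi=1_\Delta\log k$. Outside an event of probability at most $(N^2+3)e^{-N(b-C)}$, we have $\int f_0^N\jv\le b$ and none of these events occurs. Conservation of mass and $\Pi_N\le f^N$ then give $Q^N(1)\le Cb$ and $Q^N(t\in\Delta)\log k\le Cb$. Each collision changes $\int f^N\jv$ by at most $C/N$. Hence $\sup_t\int f_t^N\jv\le Cb$, and then $Q^N(\log\jv)\le Cb$. This proves the first claim.

On $\Gamma_L^N$ the fluxes lie in a relatively compact subset of $\ms M$, and the densities take values in a compact subset of $\ms F$. Moreover
\[
\big\|(f^N_t)^\sharp-(f^N_s)^\sharp\big\|_{L^1}\le4\,Q^N\big((s,t]\big).
\]
With the moment bound, this shows that the paths $f^N$ are asymptotically equicontinuous in the bounded Lipschitz distance. A subsequence therefore converges uniformly to a continuous path $f$, with $Q^N\to Q$, and the convergence of the densities is tame. The measure $Q$ has no atoms in time, and $P_N\phi\to\phi$ uniformly for Lipschitz $\phi$. We can thus pass to the limit in the microscopic balance equation, and $(f,Q)\in\ms S$. The compactness of $\ms A_L$ follows by a diagonal argument.
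\end{proof}

\begin{lemma}[Local upper bound]\label{l:up}
Let $B$ be of positive type. For $X\in\ms X$, $b<I(X)$ and $L>0$, there is an open set $\mc O\ni X$ such that
\[
\limsup_N\frac1N\log\bb P^N\big(X^N\in\mc O\cap\Gamma^N_L\big)\le-b .
\]
\end{lemma}

\begin{proof}
If $X\notin\ms A_L$, some neighborhood of $X$ is disjoint from $\Gamma_L^N$ for large $N$. Assume then that $X=(f,Q)\in\ms A_L$.

\emph{Step 1.} Let $W_t=\prod_\alpha\binom m{n_\alpha(t)}$. After a collision, the rate of the reversed collision is
\[
\Pi_N^{\rm rev}=a_N\Big(1-f+\frac1m\Big)\Big(1-f_*+\frac1m\Big)\Big(f'+\frac1m\Big)\Big(f'_*+\frac1m\Big),
\]
where in this formula $f$ stands for $f^N_{t-}$. At each collision, $\Pi_N/\Pi_N^{\rm rev}=W_t/W_{t-}$.

Set $\mc R_N=(\Pi_N\Pi_N^{\rm rev})^{1/2}$. For $F\in C_b(\mc K)$, use \eqref{mart} with $G=e^F\mc R_N/\Pi_N$, and $G=1$ where $\Pi_N=0$. The product of $G$ over the collisions telescopes to $e^{NQ^N(F)}(W_0/W_T)^{1/2}$. For $\psi\in C_c(\Omega)$, multiply \eqref{mart} by $Y_N=W_0^{-1/2}\exp(N\int\psi f_0^N)$, which depends only on the initial configuration. We get $\bb E^Ne^{N\Lambda_N}\le\bb E^NY_N$, where
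\[
\Lambda_N=\int\psi f^N_0+Q^N(F)-\frac1{2N}\log W_T-\int\big(e^F\mc R_N-\Pi_N\big)\de\lambda .
\]

By independence,
\[
\bb E^NY_N=\prod_\alpha(1+e^{-u_\alpha})^{-m}\sum_{n=0}^m\binom mn^{1/2}e^{n(\psi_\alpha-u_\alpha)} .
\]
Fix $L'$ such that $\psi$ vanishes for $|v|\ge L'$. For the cells meeting $\{|v|\le L'\}$, the Cauchy--Schwarz inequality bounds the sum by $(m+1)^{1/2}(1+e^{2(\psi_\alpha-u_\alpha)})^{m/2}$. There are $O(N/m)$ such cells, so the factors $m+1$ contribute $e^{o(N)}$. For the other cells the sum is at most $(1+e^{-u_\alpha})^m$. Letting $N\to\infty$ and then $L'\to\infty$, we obtain
\begin{equation}\label{Z}
\limsup_N\frac1N\log\bb E^Ne^{N\Lambda_N}\le\mc Z(\psi):=\frac12\int\log\big(1+e^{2(\psi-u)}\big)-\int\log(1+e^{-u}).
\end{equation}

\emph{Step 2.} Consider realizations $X^N\in\Gamma_L^N$ that converge to $X$ along a subsequence. Since $\binom mn\le e^{-m\s(n/m)}$, we have $-\frac1N\log W_T\ge\mc H(f^N_T)$. By lower semicontinuity,
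\[
\liminf_N\Big(-\frac1N\log W_T\Big)\ge\mc H(f_T).
\]
Next, $\mc R_N\le\mc R(f^N)+Cm^{-1/2}$ and $\mc R_N\le C(f^N+f^N_*)$. We use the first bound for bounded velocities and the second, with the moment bound, for large ones. Then \eqref{usc} gives
\[
\limsup_N\int e^F\mc R_N\de\lambda\le\int e^F\mc R(f)\de\lambda .
\]
Finally, since $B$ is of positive type, \eqref{quart} and \eqref{diag} give
\[
\liminf_N\int\Pi_N\de\lambda\ge\int\Pi(f)\de\lambda .
\]
Altogether, $\liminf_N\Lambda_N-\mc Z(\psi)\ge I_{F,\psi}$, where
\[
I_{F,\psi}=\int\psi f_0-\mc Z(\psi)+Q(F)+\frac12\mc H(f_T)-\int\big(e^F\mc R(f)-\Pi(f)\big)\de\lambda .
\]

\emph{Step 3.} By \eqref{dual} with $U=2u$,
\[
\sup_{F,\psi}I_{F,\psi}=\Ent(f_0|\rho)+\frac{\mc H(f_T)-\mc H(f_0)}2+\E(Q|\mc R(f))+\int\big(\Pi(f)-\mc R(f)\big)\de\lambda .
\]
The entropies $\mc H(f_0)$ and $\mc H(f_T)$ are finite by \eqref{sbound}. By Proposition \ref{p:bal}, the supremum is either $+\infty$ or equal to $I(X)$. Choose $F$ and $\psi$ with $I_{F,\psi}>b$. There is then an open set $\mc O\ni X$ such that $\Lambda_N\ge b+\mc Z(\psi)$ on $\mc O\cap\Gamma_L^N$ for all large $N$, since otherwise we could build a sequence contradicting Step 2. Markov's inequality and \eqref{Z} conclude the proof.
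\end{proof}

\begin{lemma}[Lower bound at regular pairs]\label{l:low}
If $X$ is regular and $\mc O\ni X$ is open, then $\liminf_N\frac1N\log\bb P^N(X^N\in\mc O)\ge-I(X)$.
\end{lemma}

\begin{proof}
Write $X=(f,G\Pi(f)\lambda)$. Let $\tilde{\bb P}^N$ be the law of the process with intensity $NG\,\Pi_N$, started from independent binomial variables with parameters $m$ and $(f_0)_\alpha$. Under this law,
\[
(f^N_t)^\sharp-f^\sharp_t=(f_0^N-P_Nf_0)+(P_N-1)f_t^\sharp+P_N\int_0^t\Big(\Div\big[G(\Pi_N-\Pi(f))\big]\Big)^\sharp_s\de s+\mathsf M^N_t,
\]
where $\mathsf M^N$ is a martingale which is constant on each cube. We estimate the four terms in $L^1(\Omega)$.

The first has expected norm at most $\int\min(2P_Nf_0,m^{-1/2})$, which tends to zero. The second tends to zero uniformly in $t$, because $\{f^\sharp_t\}$ is compact in $L^1$. By \eqref{lip} and \eqref{diag}, the third is at most $C\int_0^t\|f^N_s-f_s\|_{L^1}\de s+C\delta_N$. As for the fourth, on each cube $\mathsf M^N$ has jumps of size $1/m$ at rate at most $CNh^{2d}=Cm$, and it vanishes outside a fixed bounded set. Doob's inequality gives $\tilde{\bb E}^N\sup_t\|\mathsf M_t^N\|_{L^1}\le Cm^{-1/2}$.

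By Gronwall's lemma, $\tilde{\bb E}^N\sup_t\|f^N_t-f_t\|_{L^1}\to0$. Consequently
\begin{equation}\label{rateconv}
\tilde{\bb E}^N\int|\Pi_N-\Pi(f)|\de\lambda\to0 .
\end{equation}
For bounded $\phi$, the variable $Q^N(\phi)-\int\phi\,G\,\Pi_N\de\lambda$ is centered with variance $O(1/N)$. Hence $\tilde{\bb P}^N(X^N\in\mc O)\to1$.

Let $\mathsf H_N$ be the relative entropy of $\tilde{\bb P}^N$ with respect to $\bb P^N$. By \eqref{mart},
\[
\frac{\mathsf H_N}N=\mc H(P_Nf_0)+\int f_0P_Nu+\int\log(1+e^{-P_Nu})+\tilde{\bb E}^N\int(G\log G-G+1)\Pi_N\de\lambda .
\]
Jensen's inequality gives $\mc H(P_Nf_0)\le\mc H(f_0)$. The second and third terms converge by \eqref{u} and dominated convergence, and the last one by \eqref{rateconv}. Therefore $\limsup_N\mathsf H_N/N\le I(X)$. The claim follows from the entropy inequality
\[
\log\bb P^N(X^N\in\mc O)\ge-\frac{\mathsf H_N+\log2}{\tilde{\bb P}^N(X^N\in\mc O)} . \qedhere
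\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (i) follows from Lemma \ref{l:low} and Theorem \ref{t:approx}. Statement (iii) follows from (i) and Proposition \ref{p:fail}, because every neighborhood of $X$ contains $X_k$ for large $k$.

To prove (ii), let $\mc C$ be closed and $b<\inf_{\mc C}I$. By Lemma \ref{l:comp}, choose $L$ such that $\bb P^N(X^N\notin\Gamma_L^N)\le e^{-Nb}$ for large $N$. Cover the compact set $\mc C\cap\ms A_L$ with finitely many of the open sets given by Lemma \ref{l:up}. For large $N$ they also cover $\mc C\cap\Gamma_L^N$, since otherwise Lemma \ref{l:comp} would produce a point of $\mc C\cap\ms A_L$ outside their union. Summing the local estimates and letting $b$ increase to $\inf_{\mc C}I$ gives the upper bound.

If $b<I(X)$, Lemmas \ref{l:comp} and \ref{l:up} provide an open set $\mc O\ni X$ whose probability is at most $e^{-Nb+o(N)}$. By (i), $I\ge b$ on $\mc O$. Hence $I$ is lower semicontinuous. Finally, given $b$, choose $L$ such that $\bb P^N(X^N\notin\Gamma_L^N)\le e^{-N(b+1)}$ for large $N$. If $I(X)\le b$, then by (i) every neighborhood of $X$ meets $\Gamma_L^N$ for large $N$, so $X\in\ms A_L$. The sublevel sets of $I$ are therefore compact.
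\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the contraction principle, the rate function is $\inf_QI(f,Q)$. Let $f$ be continuous and set $\mc L(p)=\int f_Tp_T-\int f_0p_0-\int f\,Dp$. For $Q\ll\lambda$, equation \eqref{bal} is equivalent to $Q(\nb p)=\mc L(p)$ for all $p\in C_c^1([0,T]\times\Omega)$. The dynamical part of the rate function is thus
\[
\inf_Q\sup_p\big\{\E(Q|\Pi(f))+\mc L(p)-Q(\nb p)\big\}.
\]
The functional $\E(\cdot|\Pi(f))$ is convex with compact sublevel sets, and the remaining terms are linear in $p$ and continuous and affine in $Q$. By the minimax theorem we may exchange the infimum and the supremum. It remains to note that $\sup_Q\{Q(\nb p)-\E(Q|\Pi(f))\}=\int\Pi(f)(e^{\nb p}-1)\de\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBBC} G. Basile, D. Benedetto, L. Bertini, E. Caglioti, \emph{Asymptotic probability of energy increasing solutions to the homogeneous Boltzmann equation}, Ann. Appl. Probab. 34 (2024), 3995--4021.

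\bibitem{BBBH} G. Basile, D. Benedetto, L. Bertini, D. Heydecker, \emph{Large time analysis of the rate function associated to the Boltzmann equation: dynamical phase transitions}, arXiv:2501.00402.

\bibitem{BBBO} G. Basile, D. Benedetto, L. Bertini, C. Orrieri, \emph{Large deviations for Kac-like walks}, J. Stat. Phys. 184 (2021).

\bibitem{BBO} G. Basile, D. Benedetto, C. Orrieri, \emph{Variational derivation of the homogeneous Boltzmann equation}, arXiv:2604.06919.

\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, \emph{Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations}, Ann. of Math. 198 (2023), 1047--1201.

\bibitem{Bo} F. Bouchet, \emph{Is the Boltzmann equation reversible? A large deviation perspective on the irreversibility paradox}, J. Stat. Phys. 181 (2020), 515--550.

\bibitem{Br} P. Br\'emaud, \emph{Point Processes and Queues: Martingale Dynamics}, Springer, 1981.

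\bibitem{CPP} M. Colangeli, F. Pezzotti, M. Pulvirenti, \emph{A Kac model for fermions}, Arch. Ration. Mech. Anal. 216 (2015), 359--413.

\bibitem{Do} J. Dolbeault, \emph{Kinetic models and quantum effects: a modified Boltzmann equation for Fermi--Dirac particles}, Arch. Ration. Mech. Anal. 127 (1994), 101--131.

\bibitem{Er} M. Erbar, \emph{A gradient flow approach to the Boltzmann equation}, J. Eur. Math. Soc. 26 (2024).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{He} D. Heydecker, \emph{Large deviations of Kac's conservative particle system and energy nonconserving solutions to the Boltzmann equation: a counterexample to the predicted rate function}, Ann. Appl. Probab. 33 (2023).

\bibitem{Le} C. L\'eonard, \emph{On large deviations for particle systems associated with spatially homogeneous Boltzmann type equations}, Probab. Theory Related Fields 101 (1995), 1--44.

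\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. III}, J. Math. Kyoto Univ. 34 (1994), 539--584.

\bibitem{MPR} A. Mielke, M. A. Peletier, D. R. M. Renger, \emph{On the relation between gradient flows and the large-deviation principle, with applications to Markov chains and diffusion}, Potential Anal. 41 (2014), 1293--1327.

\bibitem{PR} R. I. A. Patterson, D. R. M. Renger, \emph{Large deviations of jump process fluxes}, Math. Phys. Anal. Geom. 22 (2019).

\bibitem{Re} F. Rezakhanlou, \emph{Large deviations from a kinetic limit}, Ann. Probab. 26 (1998), 1259--1340.

\bibitem{Wu} Z. Wu, \emph{Fluctuating kinetic theory: a Poissonian stochastic Boltzmann equation}, arXiv:2609.06482.

\end{thebibliography}

\end{document}
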